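\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mesh}{\mathcal{T}}
\newcommand{\fes}{S^{\mathbf p}_{\mathcal T}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ndg}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{$H^3$-Regularity and Discontinuous Galerkin Methods\\ for the Biharmonic Problem on Arbitrary Convex Domains}
\author{Claude}
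\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the solution of the clamped biharmonic problem with a load in $H^{-1}$ belongs to $H^3$ on \emph{every} bounded convex domain of $\R^d$, $d\ge2$, with a constant that depends on $d$ alone. This is the fourth-order counterpart of Kadlec's theorem for the Poisson problem. It was known for smooth domains and for individual convex polygons and polyhedra, with constants depending on the domain. In the plane, it implies $H^2\times H^1$ regularity of the Stokes problem on all convex domains. The proof integrates a weighted inequality for the bilaplacian against the mean curvature of the boundary. As a consequence, the symmetric interior penalty discontinuous Galerkin finite element method (DGFEM) on polytopic meshes converges with order one in the energy norm and order two in the broken $H^1$-seminorm. These bounds involve only the load, and their constants are independent of the number and size of the faces of both the elements and the domain.
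\end{abstract}

\section{Introduction}

The biharmonic equation describes thin clamped plates and, through the stream function, slow viscous flow in the plane. Since $C^1$ elements are awkward to build, it is often discretized by interior penalty methods; see \cite{Baker,BrennerSung,SuliMoz,GeorgoulisHouston}. Whatever the method, a rate of convergence rests on the regularity of the solution, and duality arguments rest on a regularity \emph{estimate}. For the Poisson problem this input is classical. By Kadlec's theorem \cite{Kadlec,Grisvard}, the solution lies in $H^2$ on every convex domain, and $\|D^2u\|\le\|\Delta u\|$ regardless of the shape.

Independence of the shape is particularly important for DGFEMs on polygonal and polyhedral (\emph{polytopic}) meshes \cite{CDGH}. Their purpose is to represent a complicated geometry with few elements, each of which may have very many faces. Dong \cite{Dong} analysed the symmetric interior penalty DGFEM for the biharmonic problem on such meshes. For degrees $p=2,3$, he obtained error bounds whose constants do not depend on the number or size of the faces of an element. Inverse estimates for higher degrees on very general elements were then given in \cite{CDG}, $hp$-optimal bounds on standard meshes in \cite{DongMascotto}, and quasi-optimality under minimal regularity on polytopic meshes in \cite{Tran}.

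These results bound the error by a norm, or a best approximation error, of the unknown solution. The geometry of the \emph{domain} remains hidden in that quantity. For example, the bounds in \cite{Dong} require an $H^l$-norm with $l>7/2$, which is in general infinite on a convex polygon with an angle close to $\pi$. A convex polygon with many sides always has such an angle. The natural substitute is
\begin{equation}\label{eq:main}
\|D^3u\|_{L_2(\Omega)}\le C\,\|\Delta^2u\|_{H^{-1}(\Omega)},\qquad u\in H^2_0(\Omega).
\end{equation}
This estimate is known on each fixed convex polygon \cite{BlumRannacher,Grisvard} and polyhedron \cite{MazyaRossmann}. The same is true of its analogue for the Stokes system \cite{KelloggOsborn,Dauge}. The proofs use corner and edge expansions, and give no control of $C$ as the corners multiply and flatten. On general convex domains, Kozlov and Maz'ya \cite{KozlovMazya} ($d=2$) and Mayboroda and Maz'ya \cite{MM} (all $d$) proved that the \emph{second} derivatives are bounded for smooth loads, and Kilty and Shen \cite{KiltyShen} solved the boundary value problems with $L_q$ data. The theory for Lipschitz domains stops at $H^{5/2}$ \cite{AdolfssonPipher}. To our knowledge, \eqref{eq:main} has remained open for general convex domains, even for $d=2$. For the corresponding question on the Stokes system, see \cite{Mazya,Tolksdorf}.

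In this work we prove \eqref{eq:main} on every bounded convex domain in every dimension, with $C$ depending only on $d$ (Theorem~\ref{thm:main}). We deduce the Stokes estimate on all planar convex domains (Corollary~\ref{cor:stokes}). We also deduce error bounds for the method of \cite{Dong} in terms of the load alone, with constants independent of the domain (Theorem~\ref{thm:dg}).

Kadlec's proof discards a boundary term of favourable sign. That argument gives $\|D^3u\|\le\|\nabla\Delta u\|$, but it does not estimate $\nabla\Delta u$, since $\Delta u$ satisfies no boundary condition. We proceed differently. Tangential differentiation, in the manner of Nirenberg, reduces the problem to an $L_2$ bound for $D^2u$ weighted by local averages of the mean curvature. For this bound we start from the weighted identities of Mayboroda and Maz'ya \cite{MM}, which have a pole at a boundary point. The two multipliers and the change of variables in Lemma~\ref{lem:weighted} come from their work. We show that these identities have a surplus, at each scale, that is \emph{linear} in the deviation of the domain from a half-space. Integrating the pole against the mean curvature produces a second such factor, and hence exactly the quadratic weight that is needed. This surplus and this integration are the main new ingredients.

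The paper is organized as follows. Sections~\ref{sec:problem} and~\ref{sec:ipdg} describe the problem and the method. Section~\ref{sec:reg1} proves \eqref{eq:main} with a constant depending on the aspect ratio of the domain, and Section~\ref{sec:reg2} removes this dependence. Section~\ref{sec:error} contains the error analysis, and Section~\ref{sec:conclusion} some concluding remarks.

\section{Problem and Method}\label{sec:problem}

We write $\|\cdot\|_U$ for the norm of $L_2(U)$, and $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L_2(\Omega)$. The tensor of derivatives of order $k$ is $D^kv$, the open ball of radius $r$ about $x$ is $B_r(x)$, and $\Sp$ is the unit sphere of $\R^d$.

\subsection{Model problem}

Let $\Omega\subset\R^d$, $d\ge2$, be bounded, open and convex, with outward unit normal $\n$. Given $f\in H^{-1}(\Omega)$, let $u\in H^2_0(\Omega)$ be the weak solution of
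\begin{equation}\label{eq:pde}
\Delta^2u=f\quad\text{in }\Omega,\qquad u=\nabla u\cdot\n=0\quad\text{on }\partial\Omega .
\end{equation}
We use the norm $\|f\|_{-1}:=\sup\{\langle f,\phi\rangle:\phi\in H^1_0(\Omega),\ \|\nabla\phi\|=1\}$. Then $f=\dv\g$ for some $\g\in L_2(\Omega)^d$ with $\|\g\|=\|f\|_{-1}$.

Set $\delta(x):=\dist(x,\partial\Omega)$ and, for $r>0$,
\[
J_rv:=|D^2v|+r^{-1}|\nabla v|+r^{-2}|v|,\qquad Jv(x):=J_{\delta(x)}v(x).
\]
We need two classical inequalities on convex domains:
\begin{align}
\|Jv\|&\le C_d\|D^2v\|=C_d\|\Delta v\|,&& v\in H^2_0(\Omega),\label{eq:hardy}\\
\|D^2v\|&\le\|\Delta v\|,&& v\in H^2(\Omega)\cap H^1_0(\Omega).\label{eq:kadlec}
\end{align}
The first combines Hardy's inequality $\|\phi/\delta\|\le2\|\nabla\phi\|$ on $H^1_0(\Omega)$ with $\|v/\delta^2\|\le\frac43\|\Delta v\|$; see \cite{Owen}. For the second see \cite[Chapter~3]{Grisvard}. Throughout, $C_d$ denotes a constant depending only on $d$.

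\subsection{Finite element spaces}

For the discretization, $d\in\{2,3\}$, $\Omega$ is a convex polytope and $f\in L_2(\Omega)$. Let $\mesh$ be a finite partition of $\Omega$ into open polytopes $\kappa$, and let $h:=\max_\kappa\diam\kappa$. The interfaces and the boundary are divided into $(d-1)$-simplices $F$, called faces, whose union is $\Gamma$. For degrees $2\le p_\kappa\le p$, we set
\[
\fes:=\{v\in L_2(\Omega):v|_\kappa\in\mathcal P_{p_\kappa}\ \text{for all }\kappa\in\mesh\},
\]
where $\mathcal P_k$ is the space of polynomials of total degree at most $k$. Derivatives of piecewise smooth functions are taken elementwise.

\subsection{Trace operators}

On a face shared by $\kappa_1$ and $\kappa_2$, with outward normals $\n_1$ and $\n_2$, the mean of the two traces is denoted by $\{\cdot\}$. The jumps are $[v]:=v_1\n_1+v_2\n_2$ and $[\nabla v]:=\nabla v_1\cdot\n_1+\nabla v_2\cdot\n_2$. On a boundary face, $\{\cdot\}$ is the trace, $[v]:=v\n$ and $[\nabla v]:=\nabla v\cdot\n$.

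\section{Interior Penalty Discontinuous Galerkin Method}\label{sec:ipdg}

For piecewise $H^2$ functions, define
\begin{align*}
b(\phi,w)&:=(\phi,\Delta w)+\int_\Gamma\big(\{\nabla\phi\}\cdot[w]-\{\phi\}[\nabla w]\big)\ud s,\\
P(v,w)&:=\int_\Gamma\big(\sigma[v]\cdot[w]+\tau[\nabla v][\nabla w]\big)\ud s,\qquad
\ndg{w}^2:=\|\Delta w\|^2+P(w,w).
\end{align*}
The method of \cite{Dong} seeks $u_h\in\fes$ such that, for all $w\in\fes$,
\begin{equation}\label{eq:dg}
B(u_h,w)=(f,w),\qquad B(v,w):=b(\Delta v,w)+b(\Delta w,v)-(\Delta v,\Delta w)+P(v,w).
\end{equation}
The penalty functions are assumed to satisfy
\begin{equation}\label{eq:penalty}
C_*\le h^3\sigma\le C^*,\qquad C_*\le h\tau\le C^*\qquad\text{on }\Gamma .
\end{equation}
For bounded degrees and quasi-uniform meshes, this includes the choice in \cite[Section~5]{Dong}.

\section{Regularity Analysis I: Bounded Aspect Ratio}\label{sec:reg1}

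Until Proposition~\ref{prop:chunky}, we assume that
\[
B_\rho(0)\subset\Omega\subset B_1(0),\qquad\partial\Omega\in C^\infty,\qquad f=\dv\g,\quad\g\in C_c^\infty(\Omega)^d .
\]
Then $u\in C^\infty(\bar\Omega)$. Smoothness is used only to justify the calculations. In this section, the constants hidden in $\lesssim$ and $\approx$ depend only on $d$ and $\rho$, and on the parameter $\Lambda$ where it occurs.

\subsection{Curvature estimates}

Let $\mathcal H\ge0$ be the sum of the principal curvatures of $\partial\Omega$, and let $\ud\mu:=\mathcal H\ud s$ on $\partial\Omega$. For $z\in\partial\Omega$ and $r>0$, put
\[
G(z,r):=\{\theta\in\Sp:z+r\theta\in\Omega\},\qquad\beta(z,r):=1-2|G(z,r)|/|\Sp| .
\]
By convexity, $G(z,r)$ lies in an open hemisphere and shrinks as $r$ grows. Thus $0\le\beta\le1$, and $\beta$ is nondecreasing in $r$.

\begin{lemma}\label{lem:geo}
There are $c_0,C_0>0$, depending only on $d$ and $\rho$, such that for $z,z'\in\partial\Omega$ and $x\in\R^d$,
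\begin{align}
\mu(B_{c_0r}(z))&\lesssim r^{d-2}\beta(z,r),&&0<r\le1,\label{eq:geo1}\\
\mu(B_r(x))&\lesssim r^{d-2},&&r>0,\label{eq:geo2}\\
|\n(z)-\n(z')|&\lesssim r^{2-d}\mu(B_{C_0r}(z)),&&|z-z'|\le r\le4 .\label{eq:geo3}
\end{align}
\end{lemma}

\begin{proof}
Minkowski's formula $\int z\cdot\n\ud\mu=(d-1)|\partial\Omega|$ and $\rho\le z\cdot\n\le1$ give $\mu(\partial\Omega)\approx1$.

There are $r_0\in(0,1)$ and $M\ge1$, depending only on $\rho$, with the following property. In suitable orthonormal coordinates $(y',y_d)$ centred at $z$, the part of $\Omega$ in the cylinder $\{|y'|<r_0,\ |y_d|<2Mr_0\}$ is $\{y_d>\psi(y')\}$, where $\psi$ is convex, $\psi(0)=0$ and $|\nabla\psi|\le M$. Let $\phi(y'):=\psi(y')-\nabla\psi(0)\cdot y'\ge0$ and $B'_s:=\{|y'|<s\}$. Since $D^2\psi\ge0$,
\[
\ud\mu=\Big(\Delta\psi-\frac{\nabla\psi\cdot D^2\psi\,\nabla\psi}{1+|\nabla\psi|^2}\Big)\ud y'\approx\Delta\phi\ud y' .
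\]

Choose $c_0$ with $2c_0\le r_0$ and $2(1+M)c_0\le1$, and let $s=c_0r$. Testing $\Delta\phi\ge0$ with a cut-off function gives $\mu(B_s(z))\lesssim s^{-2}\int_{B'_{2s}}\phi$. The last integral is the volume between the graph and its tangent plane over $B'_{2s}$. This region lies in $B_r(z)\setminus\Omega$, on the same side of the tangent plane as $\Omega$. By the monotonicity of $\beta$, its volume is at most
\[
\tfrac12|B_r(z)|-|\Omega\cap B_r(z)|\le\tfrac12|B_r(z)|\,\beta(z,r).
\]
This proves \eqref{eq:geo1}. Estimate \eqref{eq:geo2} follows from \eqref{eq:geo1} for $r\le c_0/2$, and from $\mu(\partial\Omega)\lesssim1$ otherwise.

Now let $r<r_0/4$. Convexity gives $\phi\le y'\cdot\nabla\phi$, so $\int_{\partial B'_s}\phi\le s\int_{B'_s}\Delta\phi$. As $\phi$ is convex and nonnegative,
\[
\sup_{B'_r}|\nabla\phi|\le r^{-1}\sup_{B'_{2r}}\phi\lesssim r^{-d}\int_{B'_{4r}}\phi\lesssim r^{2-d}\int_{B'_{4r}}\Delta\phi .
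\]
This yields \eqref{eq:geo3} if $C_0\ge4(1+M)$. For $r_0/4\le r\le4$, take also $C_0\ge12/r_0$. Then the ball in \eqref{eq:geo3} contains $\partial\Omega$, and the right-hand side is bounded below.
\end{proof}

For $\Lambda\ge1$ and $x\in\Omega$, define the averaged curvature
\begin{equation}\label{eq:a}
a_\Lambda(x):=\delta(x)^{1-d}\,\mu\big(B_{\Lambda\delta(x)}(x)\big).
\end{equation}
By \eqref{eq:geo2}, $\delta a_\Lambda\lesssim1$.

\subsection{A weighted inequality}

Let $\nabla_S$ and $\Delta_S$ be the gradient and the Laplacian on $\Sp$, and let
\[
Q(v):=\int_\Sp\big((\Delta_Sv)^2-2d\,|\nabla_Sv|^2\big).
\]

\begin{lemma}\label{lem:sphere}
Let $G$ be an open subset of an open hemisphere, and let $\beta:=1-2|G|/|\Sp|$. If $v\in H^2(\Sp)$ and $\phi\in H^1(\Sp)$ vanish outside $G$, then
\[
\beta\,\|v\|^2_{H^2(\Sp)}\le C_d\,Q(v),\qquad\|\nabla_S\phi\|^2_\Sp\ge(d-1)\|\phi\|^2_\Sp .
\]
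\end{lemma}

\begin{proof}
The sets $G$ and $-G$ are disjoint, and the derivatives of a Sobolev function vanish a.e.\ on its zero set. The eigenvalues of $-\Delta_S$ are $\lambda_k=k(k+d-2)$. Since $\phi(\theta)-\phi(-\theta)$ has mean zero and $\lambda_1=d-1$, the second inequality follows.

Let $V(\theta):=v(\theta)+v(-\theta)$, so that $Q(V)=2Q(v)$ and $\|V\|^2_{H^2}=2\|v\|^2_{H^2}$. Only spherical harmonics of even degree occur in $V$. On degree $k$, the form $Q$ acts as $\lambda_k(\lambda_k-2d)$. This number is zero for $k=0,2$ and comparable to $\lambda_k^2$ for $k\ge4$. Hence
\[
\|V-q\|^2_{H^2(\Sp)}\le C_d\,Q(V),
\]
where $q$ is the part of $V$ of degrees $0$ and $2$, that is, the restriction of a quadratic form. A quadratic form is determined by its value and its spherical derivatives of orders one and two at any single point of $\Sp$. By finite dimensionality and rotation invariance,
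\[
\|q\|^2_{H^2(\Sp)}\le C_d\big(q^2+|\nabla_Sq|^2+|\nabla_S^2q|^2\big)(\theta)\qquad\text{for every }\theta\in\Sp .
\]
Integrate this over $\Sp\setminus(G\cup-G)$. That set has measure $\beta|\Sp|$, and $V$ vanishes a.e.\ on it together with its derivatives. We obtain $\beta\|q\|^2_{H^2}\le C_d\|V-q\|^2_{H^2}$, and the first inequality follows.
\end{proof}

\begin{lemma}\label{lem:weighted}
For every $z\in\partial\Omega$, with $r=|x-z|$,
\begin{equation}\label{eq:weighted}
\int_\Omega\beta(z,r)\frac{(J_ru)^2}{r^d}\ud x\le C_d\int_\Omega f\;\frac{(2d+1)u-d\,(x-z)\cdot\nabla u}{r^d}\ud x .
\end{equation}
\end{lemma}

\begin{proof}
Write $x-z=e^t\theta$ and $u=e^{2t}v(t,\theta)$. Let $D\subset\R\times\Sp$ be the image of $\Omega$, and extend $v$ by zero. With $A:=\partial_t^2+\Delta_S$, the Laplacian of the cylinder, we have
\[
\Delta u=\big(A+(d+2)\partial_t+2d\big)v,\qquad\Delta^2u=e^{-2t}\big(A+(d-2)\partial_t\big)\Delta u=e^{-2t}\mathcal Lv
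\]
in $D$, where
\[
\mathcal L=A^2+\big(2dA+(d^2-4)\partial_t^2\big)+2d\,(A+d-2)\partial_t .
\]
Since $e^{2t}v_t=(x-z)\cdot\nabla u-2u$, the integral on the right of \eqref{eq:weighted} equals $\int_D\mathcal Lv\,(v-d\,v_t)$.

Because $u(z)=0$ and $\nabla u(z)=0$, Taylor's formula shows that $v$ and its derivatives are bounded in $D$. Those derivatives that contain $\partial_t$ are $O(e^t)$ as $t\to-\infty$. We integrate by parts over $D_T:=D\cap\{t>T\}$, with $T$ large and negative, and write $\simeq$ for equality up to $O(e^T)$. On the lateral boundary $\Sigma_T$ of $D_T$, the function $v$ and its gradient vanish. Testing the three parts of $\mathcal Lv$ with $v$ therefore gives
\begin{align*}
\int_{D_T}A^2v\;v&\simeq\int_{D_T}(Av)^2\simeq\int_{D_T}\big(v_{tt}^2+2|\nabla_Sv_t|^2+(\Delta_Sv)^2\big),\\
\int_{D_T}\big(2dAv+(d^2-4)v_{tt}\big)v&\simeq-\int_{D_T}\big(2d|\nabla_Sv|^2+(d^2+2d-4)v_t^2\big),\\
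2d\int_{D_T}(A+d-2)v_t\;v&\simeq d\int_{\{t=T\}}\big(|\nabla_Sv|^2-(d-2)v^2\big).
\end{align*}
The last expression is nonnegative by Lemma~\ref{lem:sphere}.

Let $\nu$ be the outward unit normal on $\Sigma_T$. Its $t$-component is $\nu_t=\theta\cdot\n$, which is nonnegative by convexity. The Hessian of $v$ on $\Sigma_T$ is $(Av)\,\nu\otimes\nu$, so $\partial_\nu v_t=\nu_tAv$. Testing with $-v_t$ gives
\begin{align*}
-\int_{D_T}A^2v\;v_t&\simeq\int_{\Sigma_T}\nu_t(Av)^2-\frac12\int_{D_T}\partial_t(Av)^2\\
&\simeq\frac12\int_{\Sigma_T}\nu_t(Av)^2+\frac12\int_{\{t=T\}}(\Delta_Sv)^2,\\
-\int_{D_T}\big(2dAv+(d^2-4)v_{tt}\big)v_t&\simeq-d\int_{\{t=T\}}|\nabla_Sv|^2,\\
-2d\int_{D_T}(A+d-2)v_t\;v_t&\simeq2d\int_{D_T}\big(v_{tt}^2+|\nabla_Sv_t|^2-(d-2)v_t^2\big).
\end{align*}
Here the terms on $\{t=T\}$ add up to $\frac12Q(v(T,\cdot))\ge0$. By Lemma~\ref{lem:sphere}, the last expression is at least $2d\int_{D_T}v_t^2$.

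Add $d$ times the second group of identities to the first, and let $T\to-\infty$. Since $2d^2-(d^2+2d-4)\ge1$, we find
\[
\int_D\mathcal Lv\,(v-d\,v_t)\ge\int_D\big(v_{tt}^2+2|\nabla_Sv_t|^2+v_t^2\big)+\int_\R Q(v(t,\cdot))\ud t .
\]
Now apply Lemma~\ref{lem:sphere} with $G=G(z,e^t)$. The claim follows because $\beta\le1$, $r^{-d}\ud x=\ud t\ud\theta$, and
\[
J_ru\le C_d\big(|v_{tt}|+|\nabla_Sv_t|+|v_t|+|\nabla_S^2v|+|\nabla_Sv|+|v|\big).\qedhere
\]
\end{proof}

We now integrate the pole against $\mu$. With $r=|x-z|$, set
\begin{align*}
Y&:=\int_{\partial\Omega}\int_\Omega\beta(z,r)\frac{(J_ru)^2}{r^d}\ud x\ud\mu(z),\\
\Psi(x)&:=\int_{\partial\Omega}\frac{(2d+1)u-d\,(x-z)\cdot\nabla u}{r^d}\ud\mu(z).
\end{align*}
The function $\Psi$ is smooth in $\Omega$ and $\g$ has compact support. Thus Lemma~\ref{lem:weighted} gives
\begin{equation}\label{eq:YPsi}
Y\le-C_d\,(\g,\nabla\Psi)<\infty .
\end{equation}

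\begin{lemma}\label{lem:lower}
For every $\Lambda\ge1$, we have $\|a_\Lambda Ju\|^2\lesssim Y$.
\end{lemma}

\begin{proof}
Fix $x\in\Omega$, and let $\delta=\delta(x)$ and $E=B_{\Lambda\delta}(x)$. For $z\in E\cap\partial\Omega$ we have $\delta\le r\le\Lambda\delta$. Hence $J_ru(x)\gtrsim Ju(x)$ and, by \eqref{eq:geo1},
\[
\beta(z,r)\ge\beta(z,\delta)\gtrsim\delta^{2-d}\mu(B_{c_0\delta}(z)).
\]
Split $E$ into a bounded number of disjoint sets $E_i$ of diameter less than $c_0\delta$. Then
\[
\int_E\mu(B_{c_0\delta}(z))\ud\mu(z)\ge\sum_i\mu(E_i)^2\gtrsim\mu(E)^2 .
\]
The integral over $z$ in the definition of $Y$ is therefore at least a constant times
\[
\delta^{2-2d}\mu(E)^2(Ju(x))^2=(a_\Lambda Ju)^2(x).
\]
Integrating over $x$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $Y\lesssim\|\g\|\,\big(\|\g\|+Y^{1/2}+\|D^3u\|\big)$.
\end{lemma}

\begin{proof}
By \eqref{eq:YPsi}, it suffices to bound $\|\nabla\Psi\|$ by the expression in brackets. Differentiate under the integral and use $r^{1-d}J_ru\lesssim\int_r^{2r}t^{-d}J_tu\ud t$. This gives
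\[
|\nabla\Psi(x)|\lesssim\int_{\partial\Omega}r^{1-d}J_ru(x)\ud\mu(z)\lesssim\int_{\delta(x)}^4\frac{\mu(B_t(x))}{t^{d-1}}\,J_tu(x)\,\frac{\mathrm dt}t .
\]
The range $t\ge\rho/2$ contributes at most a constant times $J_1u(x)$. Moreover, $\|J_1u\|\lesssim\|D^2u\|\lesssim\|\g\|$ by the energy estimate. Let $I(x)$ be the contribution of the range $t<\rho/2$.

For $y\in\partial\Omega$ and $0<s<1$, let $x_s:=(1-s)y$. Convexity gives $\rho s\le\delta(x_s)\le s$, so $I(x_s)=0$ for $s\ge1/2$. For $s<1/2$, the volume element is comparable to the product of $\mathrm ds$ and the surface measure in $y$. Substitute $t=\rho\xi$, so that $s\le\xi\le1/2$, and let $\Lambda=2/\rho$. Since $B_t(x_s)\subset B_{\Lambda\delta(x_\xi)}(x_\xi)$,
\[
t^{1-d}\mu(B_t(x_s))\lesssim a_\Lambda(x_\xi)\lesssim\xi^{-1}.
\]
Taylor expansion from $x_\xi$ to $x_s$ gives
\[
J_tu(x_s)\lesssim Ju(x_\xi)+\int_s^\xi|D^3u(x_\zeta)|\ud\zeta .
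\]
Insert both bounds, using $a_\Lambda(x_\xi)\lesssim\xi^{-1}$ for the term with $D^3u$, and exchange the order of integration in that term. We obtain
\[
I(x_s)\lesssim\int_s^{1/2}\big(a_\Lambda Ju+|D^3u|\big)(x_\xi)\,\frac{\mathrm d\xi}\xi .
\]
By Hardy's inequality, the map $\phi\mapsto\int_s^\infty\phi(\xi)\,\xi^{-1}\ud\xi$ has norm $2$ on $L_2(0,\infty)$. Integrating in $s$ and $y$ gives $\|I\|\lesssim\|a_\Lambda Ju\|+\|D^3u\|$, and Lemma~\ref{lem:lower} completes the proof.
\end{proof}

\subsection{Estimate of the third derivatives}

\begin{lemma}\label{lem:third}
We have $\|D^3u\|\lesssim K:=\|\g\|+Y^{1/2}$.
\end{lemma}

\begin{proof}
Let $\omega:=\Delta u$, so that $\Delta\omega=\dv\g$. Let $\Lambda:=4C_0+1$ and $a:=a_\Lambda$.

\emph{Step 1: extension of the normal.} Take a Whitney covering of $\Omega$ by balls $U_j=B_{\delta_j/4}(x_j)$, $\delta_j=\delta(x_j)$, whose doubles $2U_j$ have bounded overlap. Take a partition of unity $\phi_j\ge0$, supported in $2U_j$, with $|D^k\phi_j|\lesssim\delta_j^{-k}$ for $k\le3$. Let $z(x)$ be a boundary point nearest to $x$, and put $\bar\n(x):=\n(z(x))$, $z_j:=z(x_j)$ and $\n_j:=\n(z_j)$. For $x\in2U_j$ we have $|x-z_j|\le3\delta(x)$ and $|z(x)-z_j|\le4\delta(x)$. By \eqref{eq:geo3} and convexity,
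\begin{equation}\label{eq:osc}
|\bar\n-\n_j|\lesssim\delta a,\qquad0\le\bar\n\cdot(z(x)-z_j)\le(\bar\n-\n_j)\cdot(z(x)-z_j)\lesssim\delta^2a .
\end{equation}
Define
\[
N:=\sum_j\phi_j\n_j,\qquad V(x):=\sum_j\phi_j(x)\,\big(\n_j\cdot(x-z_j)\big)\,\n_j .
\]
At a fixed point $x$, compare these fields with the constant $\bar\n(x)$ and with the affine field $y\mapsto(\bar\n(x)\cdot(y-z(x)))\,\bar\n(x)$. Since $\sum_j\phi_j=1$, \eqref{eq:osc} yields
\begin{equation}\label{eq:fields}
|N-\bar\n|+\sum_{k=1}^3\delta^k|D^kN|+|DV-\bar\n\otimes\bar\n|\lesssim\delta a,\qquad|V|\le3\delta .
\end{equation}

\emph{Step 2: an interior estimate.} Caccioppoli's inequality reads
\[
\|\nabla\omega\|_{U_j}\lesssim\delta_j^{-1}\|\omega\|_{2U_j}+\|\g\|_{2U_j}.
\]
Moreover, $\sup_{U_j}a\lesssim\inf_{2U_j}a_{4\Lambda}$ and $\delta a\lesssim1$. Summing over $j$ and using Lemma~\ref{lem:lower}, we find
\begin{equation}\label{eq:interior}
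\|\delta a\nabla\omega\|\lesssim\|a_{4\Lambda}\,\omega\|+\|\g\|\lesssim K .
\end{equation}

\emph{Step 3: tangential derivatives.} Let $X:=e-(N\cdot e)N$, where $e$ is a coordinate vector, and let $w:=X\cdot\nabla u$. By \eqref{eq:fields}, $|X|\lesssim1$ and $|D^kX|\lesssim\delta^{1-k}a$ for $k=1,2,3$. As $\partial\Omega$ is smooth, $a$ is bounded. So $X$ is Lipschitz and tangent to $\partial\Omega$, and $w\in W^{2,\infty}(\Omega)$ because $\nabla u=O(\delta)$. On $\partial\Omega$ we have $w=0$ and $\nabla w=D^2u\,X=\omega\,(\n\cdot X)\,\n=0$. Hence $w\in H^2_0(\Omega)$.

With summation over $i$,
\[
\Delta w=X\cdot\nabla\omega+R,\qquad R:=2\,\partial_iX\cdot\nabla\partial_iu+\Delta X\cdot\nabla u,\qquad|R|\lesssim aJu .
\]
For $\phi\in C_c^\infty(\Omega)$, write $X\Delta\phi=\Delta(X\phi)-Z$ with $Z:=2\,\partial_iX\,\partial_i\phi+\phi\,\Delta X$. Integration by parts gives
\[
(X\cdot\nabla\omega,\Delta\phi)=-(\omega,\Delta\dv(X\phi))+(\omega,\dv Z)=(\g,\nabla\dv(X\phi))+(\omega,\dv Z).
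\]
Here $|\nabla\dv(X\phi)|\lesssim J\phi$ and $|\dv Z|\lesssim aJ\phi$. By \eqref{eq:hardy} and Lemma~\ref{lem:lower},
\[
|(\Delta w,\Delta\phi)|\lesssim\big(\|\g\|+\|aJu\|\big)\|\Delta\phi\|\lesssim K\|\Delta\phi\| .
\]
Letting $\phi\to w$ in $H^2_0(\Omega)$ gives $\|\Delta w\|\lesssim K$, and so $\|X\cdot\nabla\omega\|\lesssim K$. Write $\nabla_{\rm tan}:=(I-\bar\n\otimes\bar\n)\nabla$. Summing over $e$ and using \eqref{eq:fields} and \eqref{eq:interior}, we obtain
\begin{equation}\label{eq:tan}
\|\nabla_{\rm tan}\omega\|\lesssim K .
\end{equation}

\emph{Step 4: the normal derivative.} Split $\omega=\omega_0+\omega_1$, where $\omega_0\in H^1_0(\Omega)$ and $\omega_1\in C^\infty(\bar\Omega)$ is harmonic. Then $\|\nabla\omega_0\|\le\|\g\|$, so \eqref{eq:interior} and \eqref{eq:tan} also hold for $\omega_1$. Rellich's identity states that
\[
\dv\big(|\nabla\omega_1|^2V-2(V\cdot\nabla\omega_1)\nabla\omega_1\big)=|\nabla\omega_1|^2\dv V-2\,\nabla\omega_1\cdot DV\,\nabla\omega_1 .
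\]
Its integral is zero, since $V$ is Lipschitz and vanishes on $\partial\Omega$. By \eqref{eq:fields}, the right-hand side equals $2|\nabla_{\rm tan}\omega_1|^2-|\nabla\omega_1|^2$ up to an error $\lesssim\delta a|\nabla\omega_1|^2$. Therefore
\[
\|\nabla\omega_1\|^2\lesssim\|\nabla_{\rm tan}\omega_1\|^2+\|\delta a\nabla\omega_1\|\,\|\nabla\omega_1\|\lesssim K^2+K\|\nabla\omega_1\|,
\]
and $\|\nabla\omega\|\lesssim K$. Finally, \eqref{eq:kadlec} applied to each $\partial_iu$ gives $\|D^3u\|\le\|\nabla\omega\|$.
\end{proof}

\begin{proposition}\label{prop:chunky}
Let $\Omega$ be a bounded convex domain containing a ball of radius $\rho\diam\Omega$, and let $f\in H^{-1}(\Omega)$. Then $u\in H^3(\Omega)$ and $\|D^3u\|\le C(d,\rho)\|f\|_{-1}$.
\end{proposition}

\begin{proof}
The estimate is invariant under translations and dilations, so we may normalize $\Omega$ as above. In the smooth case, Lemmas~\ref{lem:upper} and~\ref{lem:third} give $Y\lesssim\|\g\|^2+\|\g\|Y^{1/2}$. Since $Y$ is finite, $Y\lesssim\|\g\|^2$, and hence $\|D^3u\|\lesssim\|\g\|$. By density this holds for all $\g\in L_2(\Omega)^d$.

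In general, exhaust $\Omega$ by an increasing sequence of smooth convex domains $\Omega_k\supset B_{\rho/2}(0)$. The solutions $u_k\in H^2_0(\Omega_k)$, extended by zero, are the orthogonal projections of $u$ onto increasing subspaces of $H^2_0(\Omega)$ with dense union. Thus $u_k\to u$ in $H^2(\Omega)$. The bound $\|D^3u_k\|_{\Omega_k}\lesssim\|\g\|$ passes to the limit by weak lower semicontinuity on compact subsets.
\end{proof}

\section{Regularity Analysis II: Arbitrary Aspect Ratio}\label{sec:reg2}

To remove the dependence on $\rho$, we localize at the scale of the local thickness of the domain. The local terms are controlled by a weighted energy estimate of Agmon type \cite{Agmon}.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^d$, $d\ge2$, be any bounded convex domain, and let $f\in H^{-1}(\Omega)$. Then the solution of \eqref{eq:pde} belongs to $H^3(\Omega)$, and
\[
\|D^3u\|_{L_2(\Omega)}\le C_d\,\|f\|_{-1},
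\]
where $C_d$ depends only on $d$. In particular, $\Delta^2:H^3(\Omega)\cap H^2_0(\Omega)\to H^{-1}(\Omega)$ is an isomorphism.
\end{theorem}

\begin{proof}
By the exhaustion argument above, we may assume that $\partial\Omega$ is smooth. Let $f=\dv\g$ with $\|\g\|=\|f\|_{-1}$. For $0<\eta\le1/8$, to be chosen below, define
\[
\ell(x):=\max_{y\in\bar\Omega}\big(\delta(y)-\eta|x-y|\big),\qquad x\in\bar\Omega .
\]
This function is $\eta$-Lipschitz and satisfies $\ell\ge\delta$. It is positive on $\bar\Omega$ because the boundary is smooth.

By Vitali's lemma, $\bar\Omega$ is covered by finitely many balls $U_i=B_{\ell_i}(x_i)$, with $x_i\in\bar\Omega$ and $\ell_i=\ell(x_i)$, whose doubles have overlap at most $C_d$ on $\bar\Omega$. Choose $\chi_i\in C_c^\infty(2U_i)$ with $0\le\chi_i\le1$, $\chi_i=1$ on $U_i$, and $|D^k\chi_i|\le C_d\ell_i^{-k}$ for $k\le3$. Since $|\ell-\ell_i|\le2\eta\ell_i$ on $2U_i\cap\bar\Omega$, the smooth function $m:=\sum_i\chi_i\ell_i/\sum_i\chi_i$ satisfies
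\[
\ell/2\le m\le2\ell,\qquad|D^km|\le C_d\,\eta\,\ell^{1-k},\quad k=1,2 .
\]

Let $w:=u/m\in H^2_0(\Omega)$. Both $m^{-1}\Delta(mw)$ and $m\Delta(w/m)$ differ from $\Delta w$ by at most $C_d\eta J_\ell w\le C_d\eta Jw$. Testing \eqref{eq:pde} with $w/m$ and using \eqref{eq:hardy}, we get
\[
(1-C_d\eta)\|\Delta w\|^2\le(\Delta(mw),\Delta(w/m))=-(\g,\nabla(w/m))\le C_d\|\g\|\,\|\Delta w\| .
\]
Fix $\eta$, depending only on $d$, so that the first factor is at least $1/2$. As $u=mw$, it follows that
\begin{equation}\label{eq:agmon}
\|\ell^{-1}J_\ell u\|\le C_d\|Jw\|\le C_d\|\g\| .
\end{equation}

The convex set $\Omega_i:=\Omega\cap2U_i$ has diameter at most $4\ell_i$ and contains a ball of radius $\eta\ell_i$. Indeed, there is $y$ with $\delta(y)=\ell_i+\eta|x_i-y|$. If $|x_i-y|\le\ell_i$, then $B_{\ell_i}(y)\subset\Omega_i$. Otherwise, let $y'$ be the point of the segment $[x_i,y]$ at distance $\ell_i$ from $x_i$. The concavity of $\delta$ gives $\delta(y')\ge\ell_i\delta(y)/|x_i-y|\ge\eta\ell_i$.

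Now $\chi_iu\in H^2_0(\Omega_i)$. For $\phi\in C_c^\infty(\Omega_i)$,
\begin{align*}
(\Delta(\chi_iu),\Delta\phi)={}&-(\g,\nabla(\chi_i\phi))-(\Delta u,\,2\nabla\chi_i\cdot\nabla\phi+\phi\Delta\chi_i)\\
&-\big(\nabla(2\nabla\chi_i\cdot\nabla u+u\Delta\chi_i),\nabla\phi\big).
\end{align*}
Since $\|\phi\|\le C_d\ell_i\|\nabla\phi\|$, this is at most $C_d(\|\g\|_{\Omega_i}+\|\ell^{-1}J_\ell u\|_{\Omega_i})\|\nabla\phi\|$. Proposition~\ref{prop:chunky} on $\Omega_i$ therefore gives
\[
\|D^3u\|_{\Omega\cap U_i}\le C_d\big(\|\g\|_{\Omega_i}+\|\ell^{-1}J_\ell u\|_{\Omega_i}\big).
\]
Square, sum over $i$, and use \eqref{eq:agmon}.
\end{proof}

\begin{corollary}\label{cor:stokes}
Let $\Omega\subset\R^2$ be any bounded convex domain, and let $\g\in L_2(\Omega)^2$. The weak solution of
\[
-\Delta\mathbf v+\nabla\pi=\g,\quad\dv\mathbf v=0\quad\text{in }\Omega,\qquad\mathbf v=0\quad\text{on }\partial\Omega,
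\]
satisfies $\|D^2\mathbf v\|+\|\nabla\pi\|\le C\|\g\|$ with an absolute constant $C$.
\end{corollary}

\begin{proof}
As $\Omega$ is simply connected, $\mathbf v=(\partial_2u,-\partial_1u)$ with $u\in H^2_0(\Omega)$. Testing with $(\partial_2\phi,-\partial_1\phi)$ shows that $\|\Delta^2u\|_{-1}\le\|\g\|$. Apply Theorem~\ref{thm:main}, and use $\nabla\pi=\g+\Delta\mathbf v$.
\end{proof}

\begin{remark}\label{rem:sharp}
The regularity in Theorem~\ref{thm:main} cannot be improved. Near a corner of opening $\alpha$ slightly below $\pi$, the solution in general contains a term homogeneous of degree $1+\lambda$, where $\sin\lambda\alpha+\lambda\sin\alpha=0$ and $\lambda\downarrow1$ as $\alpha\uparrow\pi$; see \cite{BlumRannacher,Grisvard}. So, for each $\varepsilon>0$, there are convex polygons and smooth loads for which $u$ belongs neither to $H^{3+\varepsilon}$ nor to $W^{3,2+\varepsilon}$.
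\end{remark}

\section{Error Analysis: Arbitrary Number of Element and Domain Faces}\label{sec:error}

We return to the method \eqref{eq:dg}. Part (i) below is the condition of \cite[Section~5]{Dong}, which restricts neither the number nor the size of the faces. Part (ii) expresses shape regularity and quasi-uniformity.

\begin{assumption}\label{ass:mesh}
There are $C_s,\gamma>0$ such that each $\kappa\in\mesh$ contains
\begin{itemize}
\item[(i)] non-overlapping $d$-simplices $\kappa_F$, one with base $F$ for each face $F\subset\partial\kappa$, such that $h\le C_s\,d\,|\kappa_F|/|F|$;
\item[(ii)] a ball $B_{\gamma h}(x_\kappa)$.
\end{itemize}
\end{assumption}

In this section, hidden constants depend only on $d$, $p$, $C_s$, $\gamma$, $C_*$ and $C^*$.

\subsection{Inverse estimates and stability}

Apply the divergence theorem on $\kappa_F$ to $v^2(x-x_F)$, where $x_F$ is the vertex opposite $F$, and sum over $F$. This gives
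\begin{equation}\label{eq:trace}
\|v\|^2_{\partial\kappa}\lesssim h^{-1}\|v\|_\kappa^2+h\|\nabla v\|_\kappa^2,\qquad v\in H^1(\kappa).
\end{equation}
We have $\kappa\subset B_h(x_\kappa)$, and equivalence of norms on $\mathcal P_p$ gives
\begin{equation}\label{eq:inverse}
h^k\|D^kq\|_{B_h(x_\kappa)}\lesssim\|q\|_{B_{\gamma h/2}(x_\kappa)},\qquad q\in\mathcal P_p,\quad k\ge0 .
\end{equation}
By \eqref{eq:trace} and \eqref{eq:penalty}, piecewise $H^2$ functions satisfy
\begin{equation}\label{eq:b}
|b(\phi,w)|\lesssim h^2\|J_h\phi\|\,\ndg w,\qquad\ndg w\lesssim\|J_hw\| .
\end{equation}
Green's formula shows that
\begin{equation}\label{eq:green}
b(\phi,w)=(\Delta\phi,w)\ \text{ if }\phi\in C^\infty(\bar\Omega),\qquad b(\phi,w)=(\phi,\Delta w)\ \text{ if }w\in H^2_0(\Omega).
\end{equation}

For $w\in\fes$, \eqref{eq:trace} and \eqref{eq:inverse} bound the face terms in $b(\Delta w,w)$ by $CC_*^{-1/2}\ndg w^2$, where $C$ depends only on $d,p,C_s,\gamma$. We assume from now on that $C_*$ is large enough in terms of these four numbers. Then
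\begin{equation}\label{eq:coercive}
B(w,w)\ge\tfrac12\ndg w^2,\qquad|B(v,w)|\lesssim\ndg v\,\ndg w,\qquad v,w\in\fes .
\end{equation}

Since $\nabla\Delta u$ need not have square integrable traces on the faces, we use a conforming companion of a discrete function, as in \cite{Gudi,Tran}.

\begin{lemma}\label{lem:smooth}
For every $w\in\fes$ there is $Ew\in C_c^\infty(\Omega)$ with $\|D^2Ew\|+\|J_h(w-Ew)\|\lesssim\ndg w$.
\end{lemma}

\begin{proof}
Fix an even smooth kernel, supported in the unit ball, that reproduces $\mathcal P_p$ under convolution. Let $\varrho$ be its rescaling to radius $\gamma h/2$. Extend $w$ by zero and set $W:=\varrho*w$. For $\phi\in C_c^\infty(\R^d)$, \eqref{eq:green} and \eqref{eq:b} give
\[
\int_{\R^d}\phi\,\Delta W\ud x=b(\varrho*\phi,w)\lesssim\|\phi\|_{\R^d}\,\ndg w .
\]
Hence $\|D^2W\|_{\R^d}=\|\Delta W\|_{\R^d}\lesssim\ndg w$.

The polynomial $w_\kappa:=w|_\kappa$ agrees with $W$ on $B_{\gamma h/2}(x_\kappa)$. By Poincar\'e's inequality and \eqref{eq:inverse} applied to $D^2w_\kappa$,
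\[
\|J_h(w_\kappa-W)\|_{B_h(x_\kappa)}\lesssim\|D^2(w_\kappa-W)\|_{B_h(x_\kappa)}\lesssim\|D^2W\|_{B_h(x_\kappa)} .
\]
If $\kappa$ meets $\{\delta<2h\}$, then by convexity $B_{6h}(x_\kappa)$ contains a ball of radius $h$ at distance at least $h$ from $\Omega$. As $W$ vanishes on that ball, $\|J_hW\|_\kappa\lesssim\|D^2W\|_{B_{6h}(x_\kappa)}$.

Let $\chi\in C_c^\infty(\Omega)$ equal one on $\{\delta\ge2h\}$ and satisfy $|D^k\chi|\lesssim h^{-k}$ for $k\le2$. Put $Ew:=\chi W$. The balls $B_{6h}(x_\kappa)$ have bounded overlap, so summing over $\kappa$ proves the claim.
\end{proof}

\subsection{Polynomial approximation}

Set $\mathcal E(f):=h\|f\|_{-1}+h^2\|f\|$. By Theorem~\ref{thm:main}, $h\|D^3u\|\le C_d\,\mathcal E(f)$.

\begin{lemma}\label{lem:approx}
There is a piecewise quadratic function $u_I$ with $\|J_h(u-u_I)\|\lesssim\mathcal E(f)$, such that $R_u(w):=b(\Delta u_I,w)-(f,w)$ satisfies
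\begin{equation}\label{eq:residual}
|R_u(w)|\lesssim\mathcal E(f)\big(\ndg w+\|\Delta\phi\|+h^{-2}\|w-\phi\|\big)
\end{equation}
for all piecewise $H^2$ functions $w$ and all $\phi\in H^2_0(\Omega)$.
\end{lemma}

\begin{proof}
The convex set $\Omega_\kappa:=\Omega\cap B_{2h}(x_\kappa)$ contains a ball of radius $\gamma h$. The Bramble--Hilbert lemma \cite[Chapter~4]{BrennerScott} provides $q_\kappa\in\mathcal P_2$ with $\|J_h(u-q_\kappa)\|_{\Omega_\kappa}\lesssim h\|D^3u\|_{\Omega_\kappa}$. Set $u_I|_\kappa:=q_\kappa$. The first claim follows by summation.

Let $\chi_\kappa$ be a smooth partition of unity on $\bar\Omega$, subordinate to the balls $B_{2h}(x_\kappa)$, with $|D^k\chi_\kappa|\lesssim h^{-k}$ for $k\le2$. Put $\tilde\omega:=\sum_\kappa\chi_\kappa\Delta q_\kappa$. Each $\Delta q_\kappa$ is constant, so $D^k\tilde\omega=\sum_\kappa(\Delta q_\kappa-\Delta u)D^k\chi_\kappa$ for $k=1,2$. Consequently,
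\[
\|\Delta u-\tilde\omega\|+h^2\|J_h(\Delta u_I-\tilde\omega)\|+h^2\|\Delta\tilde\omega-f\|\lesssim\mathcal E(f).
\]
By \eqref{eq:green} and \eqref{eq:pde},
\[
R_u(w)=b(\Delta u_I-\tilde\omega,w)+(\Delta\tilde\omega-f,w-\phi)+(\tilde\omega-\Delta u,\Delta\phi),
\]
and \eqref{eq:b} gives \eqref{eq:residual}.
\end{proof}

\subsection{A priori error analysis}

\begin{theorem}\label{thm:dg}
Let $\Omega\subset\R^d$, $d=2,3$, be any convex polytope, and let $f\in L_2(\Omega)$. Suppose that Assumption~\ref{ass:mesh} and \eqref{eq:penalty} hold, with $C_*$ sufficiently large in terms of $d,p,C_s,\gamma$. Then the solution of \eqref{eq:dg} satisfies
\begin{align}
\ndg{u-u_h}+\|D^2(u-u_h)\|&\le Ch\,\big(\|f\|_{-1}+h\|f\|\big),\label{eq:err2}\\
\|\nabla(u-u_h)\|+(\diam\Omega)^{-1}\|u-u_h\|&\le Ch^2\big(\|f\|_{-1}+h\|f\|\big).\label{eq:err1}
\end{align}
The constant $C$ depends only on $d,p,C_s,\gamma,C_*,C^*$. In particular, it is independent of $\Omega$ and of the number and size of the faces of the elements.
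\end{theorem}

\begin{proof}
Let $\eta:=u_I-u$ and $w:=u_I-u_h$. Since $u$ has no jumps,
\[
B(w,w)=B(u_I,w)-(f,w)=R_u(w)+b(\Delta w,\eta)-(\Delta\eta,\Delta w)+P(\eta,w).
\]
We bound the first term by \eqref{eq:residual} with $\phi=Ew$, and the others by \eqref{eq:inverse} and \eqref{eq:b}. With \eqref{eq:coercive}, this gives $\ndg w\lesssim\mathcal E(f)$. Lemma~\ref{lem:smooth} gives $\|D^2w\|\lesssim\ndg w$, and \eqref{eq:err2} follows.

Next, let $\psi\in L_2(\Omega)$. Let $z$, $z_I$ and $z_h$ be the exact solution, its approximation from Lemma~\ref{lem:approx}, and the discrete solution for the load $\psi$. Put $\zeta:=z_I-z$. The symmetry of $B$ and $(f,z)=(\Delta u,\Delta z)$ give
\[
(\psi,u-u_h)=B(u_I,z_I)-(\Delta u,\Delta z)-(\psi,\eta)-(f,\zeta)-B(w,z_I-z_h).
\]
By \eqref{eq:green},
\[
B(u_I,z_I)-(\Delta u,\Delta z)=b(\Delta u_I,\zeta)+b(\Delta z_I,\eta)-(\Delta\eta,\Delta\zeta)+P(\eta,\zeta).
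\]
Therefore
\[
(\psi,u-u_h)=R_u(\zeta)+R_z(\eta)-(\Delta\eta,\Delta\zeta)+P(\eta,\zeta)-B(w,z_I-z_h).
\]
Using \eqref{eq:residual} with $\phi=0$, and the first part of the proof for both loads, we conclude that
\begin{equation}\label{eq:dual}
|(\psi,u-u_h)|\lesssim\mathcal E(f)\,\mathcal E(\psi).
\end{equation}

The choice $\psi=u-u_h$ gives the $L_2$ bound, since $\mathcal E(\psi)\le2h\diam\Omega\,\|\psi\|$. Finally, take $\psi=-\Delta Ew$. Then $\|\psi\|_{-1}=\|\nabla Ew\|$ and $\|\psi\|\lesssim\mathcal E(f)$. By \eqref{eq:dual} and Lemmas~\ref{lem:smooth} and~\ref{lem:approx},
\[
\|\nabla Ew\|^2=(\psi,Ew-w)+(\psi,\eta)+(\psi,u-u_h)\lesssim h^2\mathcal E(f)^2+h\,\mathcal E(f)\|\nabla Ew\| .
\]
Thus $\|\nabla Ew\|\lesssim h\,\mathcal E(f)$. The same bound holds for $\|\nabla(w-Ew)\|$ and $\|\nabla\eta\|$. Since $u-u_h=w-\eta$, this proves \eqref{eq:err1}.
\end{proof}

\begin{remark}
For $p=2$, the orders in \eqref{eq:err2} and \eqref{eq:err1} are those observed numerically in \cite{Dong} for smooth solutions on the unit square. Theorem~\ref{thm:dg} shows that they hold uniformly over all convex polytopes and all square integrable loads, even when the faces of $\partial\Omega$ are arbitrarily small compared with $h$.
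\end{remark}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the clamped biharmonic problem is $H^3$-regular on every bounded convex domain, with a constant depending only on the dimension. The planar Stokes problem is therefore $H^2\times H^1$-regular on every convex domain. For the interior penalty DGFEM on polytopic meshes, this gives error bounds in which neither the faces of the elements nor those of the domain play any role. Theorem~\ref{thm:main} does not depend on the discretization, so it also supplies the regularity hypothesis used in the analysis of other plate elements.

The error analysis here concerns quasi-uniform meshes, and its constants depend on the polynomial degree. The regularity proof uses the scalar structure of $\Delta^2$ in Lemma~\ref{lem:weighted}. It does not cover the Stokes system on general convex domains in three dimensions, which we leave open.

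\end{document}
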